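\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\slp}{\operatorname{sl}}

\title{Tensorization of Sobolev spaces via the nonlinear resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A function on a product of metric measure spaces may be Sobolev jointly, or in each variable separately. Eriksson-Bique, Rajala and Soultanis proved that the resulting spaces $W^{1,2}(X\times Y)$ and $J^{1,2}(X,Y)$ agree, with the expected formula for the gradient, when $X$ and $Y$ are infinitesimally quasi-Hilbertian. We give a short proof that starts from the definition of weak upper gradients.

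The main point is that the resolvent of the Sobolev energy of $X$ preserves order, constants and integrals, so that it regularizes in one variable without increasing the energy in the other. The quasi-Hilbertian hypothesis is never used, and the same proof gives the result for all metric measure spaces and all $p\in(1,\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

Sobolev spaces on metric measure spaces \cite{AGS13,Che,Sha} are built on the size $|Df|$ of the gradient rather than on linear partial derivatives. This makes their behaviour under products a delicate matter.

Let $(X,d_X,\mu)$ and $(Y,d_Y,\nu)$ be metric measure spaces and let $1<p<\infty$. For a function $f$ on $X\times Y$ write $f^y=f(\cdot,y)$ and $f_x=f(x,\cdot)$. The \emph{Beppo Levi space} $J^{1,p}(X,Y)$ consists of those $f\in L^p(X\times Y)$ whose slices $f^y$ and $f_x$ are almost all in $W^{1,p}$, and whose partial gradients
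\[
|D_Xf|(x,y)=|Df^y|(x),\qquad |D_Yf|(x,y)=|Df_x|(y)
\]
lie in $L^p(X\times Y)$. The \emph{tensorization problem} is to decide whether this space equals $W^{1,p}(X\times Y)$, and whether the partial gradients determine $|Df|$ as they do in the plane.

For $p=2$, Ambrosio--Gigli--Savar\'e \cite{AGS14b} solved the problem for RCD spaces, Ambrosio--Pinamonti--Speight \cite{APS} for doubling spaces with a Poincar\'e inequality (PI spaces), and Gigli--Han \cite{GH} when one factor is an interval. Products with one PI factor are treated in \cite{ERS1,GGN}. The closest result to ours is due to Eriksson-Bique--Rajala--Soultanis \cite{ERS}. It covers $p=2$ and \emph{infinitesimally quasi-Hilbertian} factors, meaning that $W^{1,2}$ of each factor has an equivalent norm coming from a closed Dirichlet form. To our knowledge the general case has remained open, cf.\ \cite{GGN}.

\subsection{Tensorization for arbitrary factors}

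The purpose of this paper is to give a simpler proof of the theorem of \cite{ERS}. The proof turns out to need no hypothesis on the factors.

Fix a norm $\|\cdot\|$ on $\R^2$ that is non-decreasing in each variable on $[0,\infty)^2$. Give $X\times Y$ the metric $\|(d_X,d_Y)\|$ and the measure $\mu\times\nu$, and set
\[
\|(g,h)\|'=\sup\{ag+bh:\ a,b\ge0,\ \|(a,b)\|\le1\}.
\]

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be metric measure spaces and $1<p<\infty$. Then $W^{1,p}(X\times Y)=J^{1,p}(X,Y)$, and every $f$ in this space satisfies
\[
|Df|=\|(|D_Xf|,|D_Yf|)\|'\qquad\mu\times\nu\text{-a.e.}
\]
In particular, $|Df|^2=|D_Xf|^2+|D_Yf|^2$ for the metric $\sqrt{d_X^2+d_Y^2}$.
\end{thm}

For $p=2$ and infinitesimally quasi-Hilbertian factors this is \cite[Theorems 1.2 and 3.3]{ERS}.

\begin{remark}
Monotonicity of the norm is implicit in \cite{ERS}. Indeed, if $X$ is a point and $Y=\R$, the formula forces $\|(a,b)\|\ge\|(0,b)\|$ for $a,b\ge0$, which by convexity is monotonicity in $a$.
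\end{remark}

\subsection{The two inclusions}

The first half of Theorem \ref{thm:main} is \cite[Theorem 1.5]{ERS}. For $p=2$ and the Euclidean norm it goes back to \cite{AGS14b}.

\begin{thm}\label{thm:lower}
Every $f\in W^{1,p}(X\times Y)$ belongs to $J^{1,p}(X,Y)$ and satisfies $\|(|D_Xf|,|D_Yf|)\|'\le|Df|$ a.e.
\end{thm}

We borrow from \cite[Proposition 2.1]{ERS} the idea of moving along one curve in each factor at adjustable speeds. There it is applied to Lipschitz approximations of $f$. We apply it to $f$ itself, observing that $(s,t)\mapsto f(\alpha_s,\beta_t)$ is an ordinary Sobolev function on the square for almost every pair of curves.

For the second half it is convenient to keep the two variables apart.

\begin{defn}
Non-negative functions $g,h\in L^p(X\times Y)$ form a \emph{gradient pair} for $f\in L^p(X\times Y)$ if
\[
|f(\gamma_1)-f(\gamma_0)|\le\int_0^1\big(g(\gamma_t)|\alpha'_t|+h(\gamma_t)|\beta'_t|\big)\ud t
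\]
for almost every curve $\gamma=(\alpha,\beta)$ in $X\times Y$, in the sense of Section \ref{sec:notation}.
\end{defn}

\begin{thm}\label{thm:upper}
If $f\in J^{1,p}(X,Y)$, then $(|D_Xf|,|D_Yf|)$ is a gradient pair for $f$.
\end{thm}

Since $|\gamma'|=\|(|\alpha'|,|\beta'|)\|$, a gradient pair $(g,h)$ yields the weak upper gradient $\|(g,h)\|'$. Thus Theorems \ref{thm:lower} and \ref{thm:upper} together prove Theorem \ref{thm:main}.

To prove Theorem \ref{thm:upper} we regularize the slices $f^y$ by the resolvent of the energy $\int_X|Du|^p\ud\mu$. This map is nonlinear, but it preserves order, constants and integrals. Its linearization is therefore doubly stochastic, and by Jensen's inequality it cannot increase the $L^p$ norm of the gradient in $y$. To ensure that there is a linearization, we restrict the resolvent to step functions and mollify.

The proof in \cite{ERS} rests on the density in energy of Lipschitz functions and the equality of the Newtonian and test plan Sobolev spaces \cite{AGS13}, on the curvewise and canonical representations of minimal gradients \cite{ES}, and on the density theorem for products of Dirichlet forms \cite{BH}. None of these is used here. From the theory of metric Sobolev spaces we need only the elementary facts (P1)--(P3) below.

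\subsection{Notation and conventions}\label{sec:notation}

A metric measure space is a complete separable metric space with a non-zero Borel measure that is finite on bounded sets. We use Borel representatives of functions, and write $\|\cdot\|_p$ for the $L^p$ norm over the domain of the function at hand. The metric speed of a curve is $|\gamma'_t|$, set to $0$ where it does not exist.

Let $q=p/(p-1)$. A \emph{test plan} on $X$ is a Borel probability measure $\bm\eta$ on $C([0,1];X)$, concentrated on absolutely continuous curves, such that $\iint_0^1|\gamma'_t|^q\ud t\ud\bm\eta<\infty$ and the law of $\gamma_t$ is at most $C\mu$, with $C$ independent of $t$. A property holds for \emph{almost every curve} if it holds $\bm\eta$-a.e.\ for every test plan $\bm\eta$. A function $g\ge0$ is a \emph{weak upper gradient} of $u$ if
\begin{equation}\label{eq:ug}
|u(\gamma_1)-u(\gamma_0)|\le\int_0^1g(\gamma_t)|\gamma'_t|\ud t
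\end{equation}
for almost every curve. As in \cite{ERS}, $W^{1,p}(X)$ is the space of $u\in L^p(X)$ with a weak upper gradient in $L^p(X)$. The following facts are standard, see \cite[Sections 4.5 and 5]{AGS13}.

\begin{enumerate}
\item[(P1)] If $g\in L^p(X)$ is a weak upper gradient of $u$, then for almost every curve $u\circ\gamma$ agrees a.e.\ and at $t=0,1$ with an absolutely continuous function, and $|(u\circ\gamma)'_t|\le g(\gamma_t)|\gamma'_t|$ for a.e.\ $t$.
\item[(P2)] Each $u\in W^{1,p}(X)$ has an a.e.\ smallest weak upper gradient $|Du|$ in $L^p(X)$. It is sublinear in $u$, is unchanged by adding constants, does not increase under truncation, and satisfies
\[
|D(u\wedge\tilde u)|^p+|D(u\vee\tilde u)|^p\le|Du|^p+|D\tilde u|^p.
\]
\item[(P3)] For each test plan $\bm\eta$, the set $K_{\bm\eta}$ of pairs $(u,g)\in L^p(X)^2$, $g\ge0$, that satisfy \eqref{eq:ug} $\bm\eta$-a.e.\ is convex and closed, hence weakly closed.
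\end{enumerate}
Property (P3) holds because, by H\"older's inequality, $u\mapsto u(\gamma_1)-u(\gamma_0)$ and $g\mapsto\int_0^1g(\gamma_t)|\gamma'_t|\ud t$ are bounded linear maps $L^p(X)\to L^1(\bm\eta)$. For the same reason, the set of triples $(f,g,h)$ in which $(g,h)$ is a gradient pair for $f$ is weakly closed in $L^p(X\times Y)^3$.

\begin{remark}
Partial gradients can be chosen jointly Borel. By (P3), for $0\le\varphi\in L^q(X)$ the map $u\mapsto\int\varphi|Du|\ud\mu$ is lower semicontinuous on each of the closed sets $\{\||Du|\|_p\le n\}\subset L^p(X)$. So $y\mapsto|Df^y|\in L^p(X)$ is weakly measurable, and thus strongly measurable, as $L^p(X)$ is separable.
\end{remark}

\emph{From now on $\mu$ and $\nu$ are probability measures.} To reduce to this case, multiply them by bounded weights that are bounded away from zero on bounded sets. Every test plan is a countable convex combination of test plans living in bounded sets, so ``almost every curve'' keeps its meaning in $X$, $Y$ and $X\times Y$. Hence weak upper gradients are unchanged. So are the minimal ones, since the new one lies below the old one and is therefore in the old $L^p$. The original spaces $W^{1,p}$ and $J^{1,p}$ are recovered from the new ones by requiring the function and its gradients to be $p$-integrable for the original measure.

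\section{The inclusion $W^{1,p}(X\times Y)\subset J^{1,p}(X,Y)$}

In order to use Fubini's theorem we first replace the family of all test plans by one measure. This is a variant of the master test plans of Pasqualetto \cite{Pas} and Gigli--Nobili \cite{GN}. Define the \emph{slope} of $u$ along a curve $\alpha$ by
\[
\slp(u;\alpha,s)=|(u\circ\alpha)'_s|/|\alpha'_s|,
\]
and set it to $0$ where the quotient is undefined. The weak derivative $(u\circ\alpha)'$ is the a.e.\ limit of the derivatives of mollifications, so slopes of slices can be taken jointly measurable in all variables.

\begin{lemma}\label{lem:master}
There is a countable convex combination $\bm\pi_X$ of test plans on $X$ with the following properties.
\begin{enumerate}
\item[(a)] If $u,g\in L^p(X)$, $g\ge0$, satisfy \eqref{eq:ug} $\bm\pi_X$-a.e., then $g$ is a weak upper gradient of $u$.
\item[(b)] If $u\in W^{1,p}(X)$, $g\colon X\to\R$ is Borel, and $\slp(u;\alpha,s)\le g(\alpha_s)$ for $\bm\pi_X\times\mathrm ds$-a.e.\ $(\alpha,s)$, then $|Du|\le g$ a.e.
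\end{enumerate}
\end{lemma}

\begin{proof}
The complements of the sets $K_{\bm\eta}$ are open in the separable space $L^p(X)^2$, so countably many of them have the same union as all of them. Take the corresponding plans, add the plan of constant curves with law $\mu$, and combine them with positive coefficients. This gives (a). In (b), the constant curves show that $g\ge0$ a.e. By (P1), part (a) then applies to $u$ and $g\wedge|Du|$.
\end{proof}

\begin{lemma}\label{lem:slice}
If $(g,h)$ is a gradient pair for $f$, then $f\in J^{1,p}(X,Y)$, and $|D_Xf|\le g$ and $|D_Yf|\le h$ a.e.
\end{lemma}

\begin{proof}
If $\bm\eta$ is a test plan on $X$ and $(\alpha,y)$ has law $\bm\eta\times\nu$, then the law of $t\mapsto(\alpha_t,y)$ is a test plan on $X\times Y$. By Fubini's theorem, Lemma \ref{lem:master}(a) therefore applies to $f^y$ and $g^y$ for a.e.\ $y$. The other variable is symmetric.
\end{proof}

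\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $\rho=|Df|$. By the triangle inequality, $(\|(1,0)\|\rho,\|(0,1)\|\rho)$ is a gradient pair for $f$, so $f\in J^{1,p}(X,Y)$ by Lemma \ref{lem:slice}.

For curves $\alpha$ in $X$ and $\beta$ in $Y$, and for $e=(e_1,e_2)\in\R^2$, define on $[0,1]^2$
\[
F(s,t)=f(\alpha_s,\beta_t),\qquad
M_e(s,t)=\rho(\alpha_s,\beta_t)\,\big\|(|e_1||\alpha'_s|,|e_2||\beta'_t|)\big\|.
\]
By H\"older's inequality these functions are integrable for $\bm\pi_X\times\bm\pi_Y$-a.e.\ $(\alpha,\beta)$. Restricting $(s,t)\mapsto(\alpha_s,\beta_t)$ to a fixed segment in the square turns a product of test plans into a test plan on $X\times Y$. Hence, by \eqref{eq:ug} and Fubini's theorem, a.e.\ $(\alpha,\beta)$ satisfies
\[
|F(z+re)-F(z)|\le\int_0^rM_e(z+\tau e)\ud\tau
\]
for all rational $e$ and $r>0$, and a.e.\ $z$ with $z,z+re\in[0,1]^2$. Dividing by $r$ and letting $r\to0$ in the sense of distributions, we get $F\in W^{1,1}((0,1)^2)$ and
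\[
|e_1\partial_sF+e_2\partial_tF|\le M_e.
\]
At a.e.\ $(s,t)$ this holds for all rational $e$, and so by continuity for all $e\in\R^2$.

Fix $a,b>0$. Take $e=(\pm a/|\alpha'_s|,\pm b/|\beta'_t|)$, with the signs of $\partial_sF$ and $\partial_tF$, and with an entry replaced by $0$ if its denominator vanishes. The partial derivatives of $F$ agree a.e.\ with the derivatives of its slices, so
\[
a\,\slp(f^{\beta_t};\alpha,s)+b\,\slp(f_{\alpha_s};\beta,t)\le\|(a,b)\|\,\rho(\alpha_s,\beta_t)
\]
for a.e.\ $(\alpha,s,\beta,t)$. For a.e.\ fixed $(\beta,t)$ we have $f^{\beta_t}\in W^{1,p}(X)$, and the second and third terms depend on $(\alpha,s)$ only through the point $x=\alpha_s$. Lemma \ref{lem:master}(b) thus gives
\[
a\,|D_Xf|(x,\beta_t)+b\,\slp(f_x;\beta,t)\le\|(a,b)\|\,\rho(x,\beta_t)
\]
for a.e.\ $(x,\beta,t)$. Now fix $x$ and apply Lemma \ref{lem:master}(b) in $Y$ to obtain
\[
a|D_Xf|+b|D_Yf|\le\|(a,b)\|\,\rho\qquad\mu\times\nu\text{-a.e.}
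\]
Letting $a,b$ range over the positive rationals finishes the proof.
\end{proof}

\section{The inclusion $J^{1,p}(X,Y)\subset W^{1,p}(X\times Y)$}

Fix $\eps\in(0,1)$. For $k\in L^\infty(X)$ consider the functional
\[
E_k(u)=\|u-k\|_2^2+\eps\||Du|\|_p^p,\qquad u\in W^{1,p}(X)\cap L^\infty(X).
\]
The map sending $k$ to the minimizer of $E_k$ is the \emph{resolvent}. Its properties below are well known, cf.\ \cite[Section 4]{AGS14a} and \cite{CG}. We include the proof.

\begin{lemma}\label{lem:resolvent}
The functional $E_k$ has a unique minimizer $Rk$, and $\|Rk\|_\infty\le\|k\|_\infty$. For $k,l\in L^\infty(X)$ and $c\in\R$,
\begin{equation}\label{eq:R}
k\le l\ \Rightarrow\ Rk\le Rl,\qquad R(k+c)=Rk+c,\qquad\int_XRk\ud\mu=\int_Xk\ud\mu.
\end{equation}
\end{lemma}

\begin{proof}
Truncation at $\pm\|k\|_\infty$ does not increase $E_k$, so weak compactness and (P3) give a minimizer within these bounds. It is unique by strict convexity. The two identities in \eqref{eq:R} hold because $E_{k+c}(u+c)=E_k(u)$ and because $c\mapsto E_k(Rk+c)$ is minimal at $c=0$. If $k\le l$, $u=Rk$ and $\tilde u=Rl$, then expanding the squares and using (P2) gives
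\[
E_k(u\wedge\tilde u)+E_l(u\vee\tilde u)\le E_k(u)+E_l(\tilde u)-2\int_X(u-\tilde u)^+(l-k)\ud\mu.
\]
Thus $u\wedge\tilde u$ also minimizes $E_k$, and so $u\le\tilde u$.
\end{proof}

Let $A_1,\dots,A_N$ be a Borel partition of $X$ into sets of positive measure, and identify $w\in\R^N$ with the step function $\sum_iw_i\chi_{A_i}$. In particular, $w+c$ means that $c$ is added to every coordinate. We interpolate $R$ smoothly between the points of the lattice $\eps\Z^N$ without losing \eqref{eq:R}.

\begin{lemma}\label{lem:smooth}
There is a smooth partition of unity $(\theta_k)_{k\in\eps\Z^N}$ on $\R^N$, with $\theta_k(w)=0$ for $\|w-k\|_\infty>2\eps$, such that the derivatives $\partial_i=\partial/\partial w_i$ of
\[
\Phi(x,w)=\sum_k\theta_k(w)\,Rk(x)
\]
satisfy, for all $w$ and all $x$ outside a fixed null set,
\begin{equation}\label{eq:stochastic}
\partial_i\Phi(x,w)\ge0,\qquad\sum_i\partial_i\Phi(x,w)=1,\qquad\int_X\partial_i\Phi(\cdot,w)\ud\mu=\mu(A_i).
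\end{equation}
\end{lemma}

\begin{proof}
Outside one null set, the first two relations in \eqref{eq:R} hold pointwise for all $k,l\in\eps\Z^N$ and $c\in\eps\Z$. Let $[w]$ denote $w$ with each coordinate rounded down to $\eps\Z$, and put
\[
\Phi_0(x,w)=\frac1\eps\int_0^\eps R[w+s](x)\ud s=\sum_k\sigma_k(w)\,Rk(x).
\]
(This is the classical Freudenthal--Kuhn interpolation.) Here $\sigma_k(w)$ is the proportion of $s\in[0,\eps]$ with $[w+s]=k$, which vanishes if $\|w-k\|_\infty>\eps$. The function $\Phi_0$ is non-decreasing in each $w_i$, and
\[
\Phi_0(x,w+c)=\Phi_0(x,w)+c\quad(c\in\R),\qquad\int_X\Phi_0(\cdot,w)\ud\mu=\sum_i\mu(A_i)w_i.
\]
The first identity holds because $s\mapsto R[w+s](x)-s$ is $\eps$-periodic. The second follows from \eqref{eq:R} and $\frac1\eps\int_0^\eps[w+s]\ud s=w$. Convolution in $w$ with an even non-negative mollifier $\psi$ supported in $[-\eps,\eps]^N$ preserves these three properties. Take $\theta_k=\sigma_k*\psi$ and differentiate them.
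\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Write $g=|D_Xf|$ and $h=|D_Yf|$. Truncation does not increase partial gradients, and gradient pairs pass to limits, so we may assume that $f$ is bounded.

\smallskip\noindent\emph{Step 1: the approximation.}
Given a partition as above, set
\[
v_i(y)=\frac1{\mu(A_i)}\int_{A_i}f^y\ud\mu,\qquad h_i(y)=\frac1{\mu(A_i)}\int_{A_i}h^y\ud\mu,\qquad v=(v_1,\dots,v_N).
\]
For each test plan on $Y$, Fubini's theorem lets us average the inequality \eqref{eq:ug} for $(f_x,h_x)$ over $x\in A_i$. Hence $h_i\in L^p(Y)$ is a weak upper gradient of $v_i$. The step function $v(y)$ is the orthogonal projection of $f^y$ onto $\R^N\subset L^2(X)$, and indicators of rectangles span a dense subspace of $L^2(X\times Y)$. We can therefore choose the partition so that
\begin{equation}\label{eq:partition}
\int_Y\|v(y)-f^y\|_2^2\ud\nu(y)\le\eps^2.
\end{equation}
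With $\Phi$ from Lemma \ref{lem:smooth}, define $f_\eps(x,y)=\Phi(x,v(y))$ and
\[
G_\eps(x,y)=\sum_k\theta_k(v(y))\,|DRk|(x),\qquad H_\eps(x,y)=\sum_i\partial_i\Phi(x,v(y))\,h_i(y).
\]
As $v$ is bounded, $f_\eps$ is a smooth function of finitely many Sobolev functions $Rk(x)$ and $v_i(y)$. The two projections of a test plan on $X\times Y$ are test plans, since the measures are finite. So by (P1), for almost every curve $\gamma=(\alpha,\beta)$, the function $f_\eps\circ\gamma$ agrees a.e.\ and at the endpoints with an absolutely continuous function with derivative
\[
\sum_k\theta_k(v(\beta_t))\,(Rk\circ\alpha)'_t+\sum_i\partial_i\Phi(\alpha_t,v(\beta_t))\,(v_i\circ\beta)'_t.
\]
Since $\theta_k\ge0$ and $\partial_i\Phi\ge0$, this is at most $G_\eps(\gamma_t)|\alpha'_t|+H_\eps(\gamma_t)|\beta'_t|$ in absolute value for a.e.\ $t$. Thus $(G_\eps,H_\eps)$ is a gradient pair for $f_\eps$.

\smallskip\noindent\emph{Step 2: the estimates.}
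By \eqref{eq:stochastic} and Jensen's inequality, used twice,
\[
\int_XH_\eps(x,y)^p\ud\mu(x)\le\sum_i\mu(A_i)\,h_i(y)^p\le\int_Xh(x,y)^p\ud\mu(x).
\]
Hence $\|H_\eps\|_p\le\|h\|_p$.

Next put $r(y)=\|v(y)-f^y\|_2+2\eps$, so that $\|r\|_2\le3\eps$ by \eqref{eq:partition}. Whenever $\theta_k(v(y))>0$ we have $\|k-f^y\|_2\le r(y)$. For a.e.\ $y$ the slice $f^y$ is a competitor for $E_k$, so for these $k$
\[
\|Rk-k\|_2^2+\eps\||DRk|\|_p^p\le r(y)^2+\eps\|g^y\|_p^p.
\]
Consequently
\[
\||DRk|\|_p^p\le\|g^y\|_p^p+\frac{r(y)^2}{\eps},\qquad\|Rk-f^y\|_2^2\le4r(y)^2+2\eps\|g^y\|_p^p.
\]
Average these with the weights $\theta_k(v(y))$, use convexity, and integrate in $y$:
\[
\|G_\eps\|_p^p\le\|g\|_p^p+9\eps,\qquad\|f_\eps-f\|_2^2\le36\eps^2+2\eps\|g\|_p^p.
\]

\smallskip\noindent\emph{Step 3: the limit.}
Let $\eps\to0$. Then $f_\eps\to f$ in $L^2$, and also in $L^p$ because $\|f_\eps\|_\infty\le\|f\|_\infty+2$. Along a subsequence, $(G_\eps,H_\eps)$ converges weakly in $L^p$ to some $(G,H)$. This is a gradient pair for $f$, with $\|G\|_p\le\|g\|_p$ and $\|H\|_p\le\|h\|_p$. On the other hand, $g\le G$ and $h\le H$ by Lemma \ref{lem:slice}. Therefore $(G,H)=(g,h)$. This proves Theorem \ref{thm:upper}, and with it Theorem \ref{thm:main}.
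\end{proof}

\begin{remark}
Averaging over cells of one factor and reassembling with a partition of unity is also the scheme of \cite{GH,GGN}. There the partition of unity lives on that factor, and a Poincar\'e inequality controls the resulting gradient. Here it lives on the space $\R^N$ of averages, and \eqref{eq:stochastic} provides the control. The argument requires only weak convergence of the gradient pairs, so it avoids, and does not settle, the question in \cite{ERS} on norm density of $W^{1,p}(X)\otimes W^{1,p}(Y)$ in $J^{1,p}(X,Y)$.
\end{remark}

\end{document}
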